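\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
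\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\sm}{\wedge}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{An algebraic model for torus-equivariant spectra with coefficients in a ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a torus of rank $r$ and let $k$ be a commutative ring in which $r!$ is invertible. We show that $G$-spectra with coefficients in $k$ are modelled by differential graded objects in an abelian category $\cA(G;k)$ built from equivariant formal group laws. The case $k=\Q$ is the theorem of Greenlees and Shipley, and for the circle group one may take $k=\Z$. The hypothesis is sharp: if $r!$ is not invertible, some object of $\cA(G;k)$ is not the homology of any $G$-spectrum with coefficients in $k$.
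\end{abstract}
\maketitle
\tableofcontents

\part{Introduction}
\section{Overview}

\subsection{Preamble}
Rationalization does two things at once. It replaces the sphere spectrum by an Eilenberg--Mac~Lane spectrum, and it inverts every prime. Non-equivariantly the first step already takes us to algebra, since $Hk$-modules are chain complexes for any ring $k$. Equivariantly the second step matters too, because it kills the Tate constructions linking the fixed points of a subgroup to those of its subgroups of finite index. In this paper we determine which primes must be inverted when the group is a torus.

For a compact Lie group $G$ and a commutative ring $k$, write
$$\Sp(G;k)=\Sp^G\otimes D(k)$$
for the category of modules over the inflation of $Hk$ in genuine $G$-spectra. We call its objects \emph{$G$-spectra with coefficients in $k$}. Thus $\Sp(G;\Q)$ is the category of rational $G$-spectra. If $G$ is finite, $\Sp(G;\Z)$ is Kaledin's category of derived Mackey functors \cite{Kal,PSW}. Every geometric fixed point spectrum of the unit is $Hk$, so this is a different category from that of modules over the constant Mackey functor.

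\subsection{Equivariant cohomology theories}
For a torus $G$, Greenlees \cite{tnq1,tnq2} constructed an abelian category $\cA(G)$ of finite injective dimension and a homology theory $\pi^{\cA}_*:\Sp(G;\Q)\to\cA(G)$. Greenlees and Shipley \cite[Theorem 1.1]{GS} then proved that rational $G$-spectra are Quillen equivalent to the differential graded objects of $\cA(G)$. Later work has extended this to other groups and to blocks of their categories; see for example \cite{BGK,Sp2}. These results are rational. Integrally, $\Sp(G;\Z)$ has been studied for finite groups \cite{Kal,PSW,AMR}, but we know of no earlier abelian model for $\Sp(G;k)$ when $G$ is a non-trivial torus and $k$ does not contain $\Q$.

\subsection{The classification theorem}
In Section \ref{sec:model} we define an abelian category $\cA(G;k)$. Its objects are the comodules over the Hopf algebroid of $G$-equivariant formal group laws with additive identity component. Equivariant complex bordism gives a homology theory
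$$h_*:\Sp(G;k)\lra \cA(G;k).$$
Write $D(d\cA(G;k))$ for the category of differential graded objects with the homology isomorphisms inverted.

\begin{thm}\label{thm:main}
Let $G$ be a torus of rank $r$ and let $k$ be a commutative ring. The following are equivalent.
\begin{enumerate}[(i)]
\item The integer $r!$ is invertible in $k$.
\item There is a $k$-linear equivalence of stable $\infty$-categories
$$F:\Sp(G;k)\stackrel{\simeq}{\lra}D(d\cA(G;k))$$
with $H_*\circ F\cong h_*$.
\item Every object of $\cA(G;k)$ is isomorphic to $h_*(X)$ for some $X$ in $\Sp(G;k)$.
\end{enumerate}
Furthermore, there is an equivalence $\cA(G;\Q)\simeq\cA(G)$ carrying $h_*$ to $\pi^{\cA}_*$.
\end{thm}

\begin{remark}
Both sides of (ii) are presented by combinatorial model categories, so the equivalence comes from a zig-zag of Quillen equivalences \cite[A.3.7]{HTT}. Taking $k=\Q$ therefore recovers the theorem of Greenlees and Shipley, which is not used in the proof. We make no claim that $F$ is monoidal. When (i) fails, the theorem excludes every equivalence compatible with homology, exact or not; we do not consider equivalences unrelated to $h_*$.
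\end{remark}

\subsection{Applications}
The model is integral for the circle group, and for no torus of higher rank. At a prime $p>r$ it applies with $k=\Z_{(p)}$ or $k=\Fp$, although $G$ has $p$-subgroups of every order. In all these cases $\cA(G;k)$ has finite injective dimension (Proposition \ref{prop:injdim}). The model also calculates $p$-torsion in ordinary equivariant stable homotopy in a range.

\begin{cor}
Let $p>r$ be prime. Let $X$ be a finite based $G$-CW complex whose cells $G/H\times D^j$ have $j<2p-3$, and let $Y$ be a connective $G$-spectrum. Then $[X,Y]^G\otimes\Z_{(p)}$ is the group of maps from $F(X\sm H\Z_{(p)})$ to $F(Y\sm H\Z_{(p)})$ in $D(d\cA(G;\Z_{(p)}))$.
\end{cor}

\begin{proof}
The fibre of $S_{(p)}\to H\Z_{(p)}$ is $(2p-3)$-connective, so $[X,Y]^G\otimes \Z_{(p)}=[X,Y\sm H\Z_{(p)}]^G$.
\end{proof}

\subsection{Outline of strategy}
The equivalence is a composite
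$$\Sp(G;k)\stackrel{(1)}{\simeq}\Ind(\cU^{\tp}_\infty)\stackrel{(2)}{\simeq}\Ind(\cU_\infty)\stackrel{(3)}{\simeq}D(d\cA(G;k)).$$
\begin{description}
\item[(1) Borel cochains (Section \ref{sec:diagrams})] Finite $G$-complexes give a category $\cU^{\tp}$ of modules over the diagram of rings $C^*(B(G/H);k)$. Inverting representation spheres gives $\cU^{\tp}_\infty$.
\item[(2) Formality (Section \ref{sec:formality})] If $r!$ is invertible, this diagram is formal as a diagram of associative algebras. Formality does not take care of the tensor product, so the suspension functors need a separate argument. We show that the topological and algebraic Euler classes differ by a nilpotent torsion element. Suitable powers of the suspension functors then agree, and this is enough.
\item[(3) Stabilization in algebra (Sections \ref{sec:homalg} and \ref{sec:stab})] For every $k$, inverting the algebraic spheres over the diagram of polynomial rings $H^*(B(G/H);k)$ gives the derived category of comodules.
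\end{description}
For the converse we show that, in rank $p$, a certain fundamental class is divisible by $p$. We then construct a comodule for which any realization would contradict this.

\subsection{Relationship to other results}
The idea of reducing to a formal diagram of polynomial rings is from \cite{GS}. There the sphere is first split into isotropically simple pieces, and rigidity of commutative DGAs is used. Both steps rely on rational coefficients. Here we prove formality unstably and stabilize afterwards.

The algebraic description of $\cA(G;k)$ rests on work of Cole--Greenlees--Kriz, Hausmann and Hausmann--Meier \cite{CGK,Hau,HM}. Comodules over equivariant bordism also appear in the synthetic spectra of Allen and Piessevaux for finite abelian groups \cite{AP}. Deducing formality from a pure weight grading is a standard method; see \cite{CH}. It is known that chains on tori are not functorially formal over the integers \cite{Totaro,ST}, and that obstructions of this kind appear in degree $p$ \cite{Petrov}. Lemma \ref{lem:unique} is a form of a result of Patchkoria and Pstr\k{a}gowski \cite{PP}, and Lemma \ref{lem:building} is a variant of the Solomon--Tits theorem in the spirit of Lusztig \cite{Lus}. We include proofs of both.

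\subsection{Conventions}
From now on $G$ is a torus of rank $r\geq1$, the case $r=0$ being trivial. Spaces and spectra are given coefficients in $k$ without comment, smash products are over $k$, and $DX$ is the dual of $X$. We write $\Map$ for mapping complexes. The shift of internal degree is $\Sigma$, and the shift of a cochain complex of graded objects is $[1]$.

The character group $\Lambda$ of $G$ is written additively. A subgroup $L\subseteq\Lambda$ has a common kernel $L^\perp\subseteq G$, and $T_L=G/L^\perp$ is the torus with character group $L$. If $\alpha_1,\dots,\alpha_c$ is a basis of $L$, then
\begin{equation}\label{eq:orbit}
G/L^\perp= S(\alpha_1)\times\dots\times S(\alpha_c).
\end{equation}
A \emph{representation} $V$ is a finite direct sum of non-trivial characters, and $V^L$ is the sum of those lying in $L$. A \emph{virtual representation} is a formal difference of complex representations, with trivial summands allowed. Dimensions of representations are complex.

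\subsection{Organization of the paper}
Section \ref{sec:model} defines the model. Sections \ref{sec:diagrams} to \ref{sec:stab} construct the three equivalences. Section \ref{sec:homology} identifies the homology functor, which proves (i)$\Rightarrow$(ii), and treats the case $k=\Q$. The implication (ii)$\Rightarrow$(iii) is clear, since a comodule may be given the zero differential. Sections \ref{sec:div} and \ref{sec:unreal} prove (iii)$\Rightarrow$(i).

\section{The algebraic model}\label{sec:model}

\subsection{Definition of the category}
Let $(\bL_G,S_G)$ be the graded Hopf algebroid classifying $G$-equivariant formal group laws and their strict isomorphisms \cite{CGK,HM}. Completion at the trivial character makes $\bL_G$ an algebra over the Lazard ring $\bL$. Let $\bL\to k[b_1,b_2,\dots]$ classify the law with exponential $x+\sum b_ix^{i+1}$, and put
$$A=\bL_G\otimes_{\bL}k[b_1,b_2,\dots],\qquad \Gamma=S_G\otimes_{\bL}k[b_1,b_2,\dots].$$
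Thus $A$ classifies equivariant formal group laws over $k$-algebras whose completion at the trivial character is given a strict isomorphism to the additive law. The ring $\Gamma$ classifies strict isomorphisms respecting this structure.

\begin{defn}
The category $\cA=\cA(G;k)$ consists of the graded $(A,\Gamma)$-comodules. The category $d\cA$ consists of comodules with a differential of degree $-1$ that is a map of comodules.
\end{defn}

We give $d\cA$ the injective model structure, with monomorphisms as cofibrations and homology isomorphisms as weak equivalences (see \cite{BR}). Its $\infty$-category is $D(d\cA)$. We write $D(\cA)$ for the derived category of cochain complexes of graded comodules. Tensor products of comodules are over $A$.

\subsection{Connection with topology}
Let $\E=MU_G\sm Hk$, where $MU_G$ is homotopical complex bordism \cite{tD}. An object of $\Sp(G;k)$ is \emph{evenly built} if it is obtained by finitely many extensions from spheres $S^V$ of virtual representations. We use the following known facts.
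\begin{enumerate}[(B1)]
\item There are Thom isomorphisms $MU_G\sm S^V\simeq\Sigma^{2\dim V}MU_G$ \cite{tD}.
\item For every closed subgroup $H$, the $MU_*$-module $MU^H_*$ is free on generators of even degree \cite{Com}.
\item The Hopf algebroid $(\pi^G_*MU_G,\pi^G_*(MU_G\sm MU_G))$ is $(\bL_G,S_G)$; see \cite[Theorem 5.52]{Hau} and \cite[Section 1.1]{HM}.
\item We have $\E=\colim_n Y_n$, with compatible unit maps $S^0\to Y_n$ whose cofibres $\overline Y_n$ are evenly built. Indeed, one may take $Y_n=\Sigma^{-V}\mathrm{Th}(\gamma\to \mathrm{Gr}_{\dim V}(V\oplus V))$ for an exhausting sequence of complex representations $V$, filtered by Schubert cells.
\end{enumerate}
By (B2), $\pi_*^H\E=MU_*^H\otimes_{MU_*}H_*(MU;k)$ is even for all $H$. Hence, if $Y$ is evenly built, $\E\sm Y$ is a finite sum of even suspensions of $\E$. It follows from (B3) and (B4) that $A=\pi^G_*\E$ and $\Gamma=\pi^G_*(\E\sm\E)$, that $\Gamma$ and $\overline\Gamma=\Gamma/A$ are flat over $A$, and that
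$$h_*(X)=\pi^G_*(\E\sm X)$$
is a comodule. Since $\Gamma$ is the colimit of the dualizable comodules $h_*(Y_n)$, every comodule is a quotient of a sum of dualizable ones \cite[Section 1.4]{Hov}.

A comodule $M$ gives a cosimplicial module $M^{(n)}=\Gamma^{\otimes n}\otimes M$ over the cosimplicial ring $A^{(n)}=\pi^G_*(\E^{\sm(n+1)})$. Its cohomology is $\Ext^s(M):=\Ext^{s,*}_{\cA}(A,M)$, and $\Ext^0(M)$ is the module of primitives.

\subsection{Euler classes and strata}
Write $\Sigma^VM=h_*(S^V)\otimes M$. The inclusion $S^0\to S^\alpha$ induces a comodule map $a_\alpha:A\to\Sigma^\alpha A$. Under the Thom isomorphism this is multiplication by the Euler class $e_\alpha\in A_{-2}$. In any $A$-algebra, the characters $\alpha$ with $e_\alpha=0$ form a subgroup of $\Lambda$ \cite[Section 2]{HM}. Thus the ideal $I_L=(e_\alpha\mid\alpha\in L)$ is generated by the Euler classes of any generating set of $L$.

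\begin{lemma}\label{lem:regular}
The Euler classes of a basis of $L$ form a regular sequence in $A$. The ideal $I_L$ is invariant, and $A/I_L=\pi_*^{L^\perp}\E=h_*(D(G/L^\perp_+))$.
\end{lemma}

\begin{proof}
Let $H_i$ be the common kernel of the first $i$ basis elements. Then $S(\alpha_{i+1})=H_i/H_{i+1}$ as an $H_i$-space, so there is a long exact sequence
$$\cdots\lra\pi^{H_i}_{*+2}\E\xrightarrow{e_{\alpha_{i+1}}}\pi_*^{H_i}\E\lra\pi_*^{H_{i+1}}\E\lra\cdots.$$
By evenness it is short exact.
\end{proof}

Let $\cE_L$ be the multiplicative set generated by the $e_\alpha$ with $\alpha\notin L$. Inverting it is an operation on comodules, namely a colimit along the maps $a_\alpha$. Put
$$B_L=(A/I_L)[\cE_L^{-1}]=\pi_*\Phi^{L^\perp}\E.$$
A module or comodule is \emph{concentrated at $L$} if each element is killed by a power of $I_L$ and $\cE_L$ acts invertibly.

\begin{lemma}\label{lem:strata}
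The ring $B_L$ is faithfully flat over $k$. If a comodule $M$ is concentrated at $L$, then $\Ext^s(M)=0$ for $s>0$, and $\Ext^0(M)\ne0$ unless $M=0$. If also $I_LM=0$, then $M=B_L\otimes_k\Ext^0(M)$.
\end{lemma}

\begin{proof}
Put $H=L^\perp$. By (B4), $B_L$ is the colimit of the free $k$-modules $\pi_*\Phi^HY_n$, each of which has $k\cdot1$ as a summand. This gives faithful flatness. Since $\Phi^H$ is monoidal, $B_L^{(n)}=\pi_*\Phi^H(\E^{\sm(n+1)})=B_L^{\otimes_k(n+1)}$. So when $I_LM=0$, the comodule $M$ is a descent datum for $k\to B_L$, and the statements are faithfully flat descent. In general, filter $M$ by the annihilators of the powers of $I_L$.
\end{proof}

\part{From $G$-spectra to diagrams of polynomial rings}

\section{Diagrams of rings and modules}\label{sec:diagrams}

\subsection{The polynomial diagram}
Consider the two diagrams
$$R^{\tp}(L)=C^*(BT_L;k),\qquad R(L)=H^*(BT_L;k)=\Sym_k(L\otimes k)$$
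on the poset of all subgroups $L$ of $\Lambda$. The first is a diagram of $E_\infty$-algebras. In the second, $L$ is placed in degree $-2$.

Let $\Mod(R)$ be the derived $\infty$-category of DG $R$-modules. An object $N$ consists of DG $R(L)$-modules $N(L)$, with compatible maps $N(L)\to N(L')$ for $L\subseteq L'$. Tensor products are derived and objectwise. Evaluation at $L$ has a left adjoint $\iota_L$, where $(\iota_LQ)(L')$ is $R(L')\otimes_{R(L)}Q$ if $L\subseteq L'$ and is zero otherwise. The \emph{cells} are the compact objects $\kappa_L=\iota_Lk$.

For a representation $V$, let $\cO(V)(L)$ be free on one generator of degree $2\dim V^L$. The structure map for $L\subseteq L'$ multiplies the generator by the product of the characters in $V^{L'}/V^L$. We have $\cO(V\oplus W)=\cO(V)\otimes\cO(W)$, and there is a map $R\to\cO(V)$ which is the identity at $L=0$. Let $\cU$ be the thick subcategory generated by the modules $\cO(V)$.

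\begin{lemma}\label{lem:cells}
The category $\cU$ is the thick subcategory generated by the cells. If $V^L=0$, the cofibre of $\kappa_L\to\kappa_L\otimes\cO(V)$ lies in the thick subcategory generated by the $\kappa_{L'}$ with $L'\supsetneq L$.
\end{lemma}

\begin{proof}
The cofibre of $R\to\cO(\alpha)$ is $\Sigma^2\kappa_{\langle\alpha\rangle}$, and $\kappa_L$ is the tensor product of the $\kappa_{\langle\alpha_i\rangle}$ over a basis of $L$. So $\kappa_L\in\cU$. Next, $\kappa_L\otimes\kappa_{\langle\alpha\rangle}$ is obtained by applying $\iota_{L+\langle\alpha\rangle}$ to the Koszul complex on a generating set of $L+\langle\alpha\rangle$. This complex is a finite sum of shifts of $k$. The remaining statements follow by induction on $\dim V$, since $R=\kappa_0$.
\end{proof}

A sequence $W_1,W_2,\dots$ of representations is \emph{exhaustive} if each non-trivial character occurs in infinitely many terms. Given such a sequence, put $V_n=W_1\oplus\dots\oplus W_n$ and
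$$\cU_\infty=\colim\big(\cU\xrightarrow{\cO(W_1)\otimes}\cU\xrightarrow{\cO(W_2)\otimes}\cU\lra\cdots\big).$$
Its objects are pairs $(N,n)$, with $(N,n)=(\cO(W_{n+1})\otimes N,n+1)$.

\subsection{Borel cochains}
Let $\cP$ be the $\infty$-category of presheaves on the orbit category of $G$ with values in $D(k)$, with the objectwise tensor product. A based $G$-space gives an object of $\cP$ by taking reduced chains of its fixed point sets. Define a lax symmetric monoidal functor $\beta:\cP\to\Mod(R^{\tp})$ by
$$\beta(X)(L)=\Map((ET_L)_+,X)=X(G/L^\perp)^{hT_L}.$$
Its left adjoint sends $N$ to the presheaf with values $k\otimes_{R^{\tp}(L)}N(L)$.

For a torus $T$, homotopy fixed points give a symmetric monoidal equivalence from the thick subcategory of $D(k)^{BT}$ generated by $k$ to the perfect $C^*(BT;k)$-modules. So $\beta$ is a symmetric monoidal equivalence from the presheaves with values in these thick subcategories to the objectwise perfect $R^{\tp}$-modules.

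Put $\cO^{\tp}(V)=\beta(S^V)$. By the Thom isomorphism it is objectwise free of rank one, with homology $\cO(V)$. Define $\cU^{\tp}$ and $\cU^{\tp}_\infty$ from these modules as above.

\begin{prop}\label{prop:top}
For any exhaustive sequence there is a $k$-linear equivalence $\Sp(G;k)\simeq\Ind(\cU^{\tp}_\infty)$ taking $S^{V-V_n}$ to $(\cO^{\tp}(V),n)$.
\end{prop}

\begin{proof}
By \eqref{eq:orbit}, the spheres $S^V$ generate the compact objects of $\cP$ as a thick subcategory. Hence $\beta$ identifies these compact objects with $\cU^{\tp}$, and smashing with $S^W$ with tensoring by $\cO^{\tp}(W)$. The category of $G$-spectra is the colimit, in presentable $\infty$-categories, of based $G$-spaces along suspensions by representation spheres \cite[Appendix C]{GM}. Tensor this colimit with $D(k)$ and pass to compact objects.
\end{proof}

\section{Formality}\label{sec:formality}
In this section $k=\Z[1/r!]$, except in Theorem \ref{thm:formal}.

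\subsection{The diagram of rings}

\begin{prop}\label{prop:formalrings}
As a functor from tori of rank at most $r$ to $E_1$-algebras over $k$, the functor $T\mapsto C^*(BT;k)$ is equivalent to $T\mapsto H^*(BT;k)$, by an equivalence inducing the identity on cohomology.
\end{prop}

\begin{proof}
For a lattice $N$, the formula $[x]\mapsto\sum_{j\leq r}x^j/j!$ defines a natural map of augmented rings
$$k[N]\lra\Sym(N\otimes k)/\Sym^{>r}.$$
Apply this degreewise to the bar construction $B_\bullet N$, where $N=\pi_1T$. The simplicial group $B_\bullet N$ is naturally equivalent to $T$. We obtain a natural map of augmented DGAs from a model of $C_*(T)$ to a DGA $C$ with a weight grading. The part of $C$ of weight $j\leq r$ is $\Sym^j(B_\bullet N\otimes k)$, whose homology is $\ext^j(N\otimes k)$ in degree $j$. Both homology rings are exterior on $N\otimes k$, because $N$ has rank at most $r$. The map is the identity in degree $1$, so it is a homology isomorphism.

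The dual of the bar construction of $C_*(T)$ is naturally equivalent to $C^*(BT)$. Therefore $C^*(BT)$ is naturally equivalent to a weight graded DGA $C'=\bigoplus C'_j$, the dual of the bar construction of $C$. The homology of $C'_j$ is concentrated in degree $-2j$. Hence the maps $C'\leftarrow\bigoplus_j\tau_{\geq-2j}C'_j\to H_*(C')$ are natural homology isomorphisms of DGAs. Composing with a natural automorphism of $H^*(BT;k)$, we may arrange that the equivalence induces the identity.
\end{proof}

We obtain a $k$-linear equivalence $\theta:\Mod(R^{\tp})\simeq\Mod(R)$ preserving homology modules. We do not assume that it respects tensor products.

\begin{lemma}\label{lem:spheres}
We have $\theta\cO^{\tp}(V)\simeq\cO(V)$. In particular $\theta$ restricts to an equivalence $\cU^{\tp}\simeq\cU$.
\end{lemma}

\begin{proof}
The module $\theta^{-1}\cO(V)$ is $\beta X$ for a presheaf $X$ with $X(G/H)\simeq\Sigma^{2\dim V^H}k$. The cells $G/H\times D^j$ of $S^V$ have $j\leq2\dim V^H$. So there is no obstruction to extending the generator $S^0\to X$ over $S^V$. The resulting map $\cO^{\tp}(V)\to\theta^{-1}\cO(V)$ induces on homology an endomorphism of $\cO(V)$ which is the identity at $0$. At each $L$ it is a scalar. The structure map from $0$ to $L$ is non-zero and $R(L)$ is torsion free, so this scalar is $1$.
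\end{proof}

\subsection{The suspension functors}
Let $\cS$ be a finite set of subgroups of $\Lambda$ which contains $0$ and is closed under sums. Each $L$ contains a largest member $\rho L$ of $\cS$. A module $N$ over $R|_{\cS}$ extends to the $R$-module $L\mapsto R(L)\otimes_{R(\rho L)}N(\rho L)$. Extension is left adjoint to restriction, fully faithful and monoidal. The same holds for $R^{\tp}$, and $\theta$ commutes with extension. If $\langle\alpha\rangle\in\cS$, then $\cO(\alpha)$ and $\cO^{\tp}(\alpha)$ are extended from $\cS$.

\begin{lemma}\label{lem:powers}
If $\langle\alpha\rangle\in\cS$, there is an $m\geq1$ such that, on modules over $\cS$, the equivalence $\theta$ carries the functor $\cO^{\tp}(\alpha)^{\otimes m}\otimes(-)$ to a functor equivalent to $\cO(\alpha)^{\otimes m}\otimes(-)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the functor is determined by a Hochschild class.}
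Let $\cS_\alpha=\{L\in\cS\mid\alpha\in L\}$, which has least element $\langle\alpha\rangle$. Let $i^*$ and $j^*$ be restriction to $\cS_\alpha$ and to its complement, with left adjoints $i_!$ and $j_!$. The functor $i_!$ is extension by zero. Given a natural transformation $c:\mathrm{id}\to\Sigma^{2m}$ on modules over $\cS_\alpha$, let $\sigma_c(N)$ be the pushout of
$$j_!j^*N\longleftarrow i_!i^*j_!j^*N\lra i_!\Sigma^{2m}i^*N,$$
where the second map is the counit followed by $c$. Up to equivalence, $\sigma_c$ depends only on the homotopy class of $c$. The construction uses no tensor product, so it is compatible with $\theta$.

The map $R\to\cO(\alpha)$ is an equivalence off $\cS_\alpha$. On $\cS_\alpha$ it is the map $R\to\Sigma^2R$ determined by $\alpha\in R(\langle\alpha\rangle)$. Tensoring with the latter gives a transformation $c:\mathrm{id}\to\Sigma^2$. Checking the pushout objectwise shows that $\cO(\alpha)^{\otimes m}\otimes(-)\simeq\sigma_{c^m}$. The same argument applies to $R^{\tp}$, using the Thom class of $\alpha$ over $BT_{\langle\alpha\rangle}$. Transporting by $\theta$ gives a second transformation $c_{\tp}$. It suffices to find $m$ with $c_{\tp}^m=c^m$.

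\emph{Step 2: the Hochschild ring.}
Modules over $R|_{\cS_\alpha}$ are modules over the graded triangular matrix algebra $Q=\bigoplus_{L\subseteq L'}R(L')$. So $c$ and $c_{\tp}$ are classes of total degree $2$ in the graded commutative ring $\HH^*(Q)$.

The algebra $Q$ has a finite resolution by finitely generated graded projective bimodules. Indeed, take the normalized bar resolution relative to $\prod_LR(L)$. It has one term for each chain $L_0\subsetneq\dots\subsetneq L_n$, induced from the $(R(L_n),R(L_0))$-bimodule $R(L_n)$. This bimodule has the finite Koszul resolution $R(L_n)\otimes\ext^*L_0\otimes R(L_0)$. Induction preserves exactness here, because $Q$ and the Koszul resolution are projective over $\prod_LR(L)$ on the left.

Consequently $\HH^*(Q)=\bigoplus\HH^{s,w}$, where $\HH^{s,w}$ is the group $\Ext^s$ in internal degree $-2w$, of total degree $s+2w$. The index $s$ is bounded, and the formation of these groups commutes with rationalization. The part with $s=0$ is the centre $R(\langle\alpha\rangle)$ of $Q$, and projection to it is evaluation on the projective module $R|_{\cS_\alpha}$. Both $c$ and $c_{\tp}$ evaluate to $\alpha$, and $c$ lies in $\HH^{0,1}$. Thus
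$$\epsilon=c_{\tp}-c\in\bigoplus_{s>0}\HH^{s,1-s/2},$$
and in particular $\epsilon$ is nilpotent.

\emph{Step 3: $\epsilon$ is torsion.}
The squaring maps of the tori $T_L$ induce an endomorphism $\psi$ of the $E_\infty$-diagram $R^{\tp}$. Rationally it is an automorphism. It takes $\alpha$ to $2\alpha$, so the induced automorphism of Hochschild cohomology takes $c_{\tp}$ to $2c_{\tp}$. By the naturality in Proposition \ref{prop:formalrings}, $\psi$ corresponds to the automorphism of $R\otimes\Q$ which is $2^w$ in degree $-2w$. This acts on $\HH^{s,w}\otimes\Q$ by $2^w$. Hence $c_{\tp}$ is rationally of weight $1$, and $\epsilon$ is rationally zero.

Choose $a,n\geq1$ with $a\epsilon=0$ and $\epsilon^n=0$, and put $m=a\cdot n!$. Then $a$ divides $\binom mi$ for $0<i<n$, so $(c+\epsilon)^m=c^m$.
\end{proof}

\begin{thm}\label{thm:formal}
Let $k$ be any commutative ring in which $r!$ is invertible. For a suitable exhaustive sequence there is a $k$-linear equivalence $\cU^{\tp}_\infty\simeq\cU_\infty$ taking $(\cO^{\tp}(V),n)$ to $(\cO(V),n)$.
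\end{thm}

\begin{proof}
The equivalences above are $\Z[1/r!]$-linear, so they extend to $k$ by base change. List the non-trivial characters as $\gamma_1,\gamma_2,\dots$, each infinitely often. Let $\cS_n$ consist of the subgroups generated by subsets of $\{\gamma_1,\dots,\gamma_n\}$. Let $m_n$ be given by Lemma \ref{lem:powers} for $\cS_n$ and $\gamma_n$, and put $W_n=\gamma_n^{\oplus m_n}$.

Let $\cU_n\subseteq\cU$ consist of the modules extended from $\cS_n$. These subcategories increase with union $\cU$. Hence $\cU_\infty$ is also the colimit of the functors $\cO(W_n)\otimes(-):\cU_n\to\cU_{n+1}$, and likewise for $\cU^{\tp}_\infty$. By Lemmas \ref{lem:spheres} and \ref{lem:powers}, $\theta$ identifies the terms of the two sequences, and each square commutes up to natural equivalence. For sequential diagrams this is all that is required.
\end{proof}

\part{Algebra}

\section{Homological algebra of comodules}\label{sec:homalg}
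In this section and the next, $k$ is arbitrary.

\subsection{Detection on strata}
Let $K(\alpha)$ be the complex $A\to A[1/e_\alpha]$ of flat comodules, in codegrees $0$ and $1$. For a subgroup $L$ with basis $\alpha_1,\dots,\alpha_c$, put
$$\Kos_L=\bigotimes_i\big(\Sigma^{-\alpha_i}A\to A\big),\qquad K_L=K(\alpha_1)\otimes\dots\otimes K(\alpha_c)\otimes A[\cE_L^{-1}].$$
The complex $\Kos_L$ lies in codegrees $-c,\dots,0$ and resolves $A/I_L$. The homology of any $K_L\otimes M$ is concentrated at $L$. Since $K(\alpha)$ is the colimit of the complexes $A\to\Sigma^{\alpha^{\oplus n}}A$, we have:
\begin{equation}\label{eq:built}
\text{$K_L$ is a sequential colimit of finite extensions of objects $\Sigma^V\Kos_L[\cE_L^{-1}][-c]$.}
\end{equation}

\begin{lemma}\label{lem:detect}
Let $M$ be a DG comodule, or a complex of comodules or of $A$-modules. Let $\Theta$ be a functor to abelian groups, defined on the tensor products of $M$ with bounded complexes of flat comodules. Suppose that $\Theta$ inverts homology isomorphisms, is half exact, and commutes with sequential colimits. If $\Theta(M)\neq0$, then $\Theta(K_L\otimes M)\ne0$ for some $L$.
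\end{lemma}

\begin{proof}
Enumerate the characters as $\gamma_1,\gamma_2,\dots$. Put $M_0=M$ and choose $x_0\neq0$ in $\Theta(M_0)$. Given $x_{n-1}\ne0$ in $\Theta(M_{n-1})$, consider the triangle
$$K(\gamma_n)\otimes M_{n-1}\lra M_{n-1}\lra M_{n-1}[1/e_{\gamma_n}].$$
If $x_{n-1}$ has non-zero image on the right, let $M_n$ be the right hand term and $x_n$ the image. Otherwise let $M_n$ be the left hand term and $x_n$ a lift, and call $\gamma_n$ a \emph{torsion} character.

Let $L$ be the subgroup generated by the torsion characters. It is generated by those with $n\leq n_0$, for some $n_0$. For $n\geq n_0$ the homology of $M_n$ is non-zero and is $I_L$-power torsion. So no inverted character lies in $L$, which means that the inverted characters are exactly those outside $L$. Also, after stage $n_0$ the torsion steps are homology isomorphisms. Hence $x_{n_0}$ has non-zero image under every finite localization of $M_{n_0}$ at elements of $\cE_L$, and so it is non-zero in $\Theta(M_{n_0}[\cE_L^{-1}])$. Finally $M_{n_0}[\cE_L^{-1}]\simeq K_L\otimes M$, since up to homology isomorphism a tensor product of complexes $K(\gamma)$ depends only on the ideal generated by the $e_\gamma$.
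\end{proof}

\begin{cor}\label{cor:cd}
For every comodule $M$ we have $\Ext^s(M)=0$ for $s>r$.
\end{cor}

\begin{proof}
The cohomology of $K_L\otimes M$ lies in codegrees $0,\dots,r$ and is concentrated at $L$. By Lemma \ref{lem:strata}, its hypercohomology $\Ext^s$ vanishes for $s>r$. Apply Lemma \ref{lem:detect}.
\end{proof}

\subsection{Generators}
For a DG comodule $M$, put $\Prim(M)=\Tot\,M^{(\bullet)}$.

\begin{prop}\label{prop:gen}
We have $\Map(A,M)\simeq\Prim(M)$ in $D(d\cA)$, and the spectral sequence $\Ext^s(H_*M)\Rightarrow\pi_*\Prim(M)$ converges strongly. The objects $\Sigma^VA$, for virtual representations $V$, are compact generators. The same holds in $D(\cA)$, with all internal shifts included among the generators.
\end{prop}

\begin{proof}
Splicing copies of $0\to A\to\Gamma\to\overline\Gamma\to0$ gives a class in $\Ext^{r+2}_{\cA}(\overline\Gamma^{\otimes(r+2)},A)$. The first argument is a sequential colimit of dualizable comodules, so this group is zero by Corollary \ref{cor:cd} and the Milnor sequence.

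The bounded above derived category of $\cA$ can be calculated with complexes of flat comodules, so it acts on $D(d\cA)$ by tensor product. It follows that in the tower of objects $\overline\Gamma^{\otimes s}\otimes M[-s]$, any $r+2$ consecutive maps have null composite. These objects are the fibres of the maps from $M$ to the partial totalizations of its cobar resolution. So $M$ is the totalization of this resolution. Since $\Map(A,\Gamma\otimes N)\simeq N$, the first two statements follow.

The $E_2$-term commutes with sums and lies in rows $0$ to $r$, so $A$ is compact, and hence so is each $\Sigma^VA$. Suppose $\Map(\Sigma^VA,M)\simeq0$ for all $V$. Then $\Prim(K_L\otimes M)\simeq0$ by \eqref{eq:built}. By Lemma \ref{lem:strata} the spectral sequence for $K_L\otimes M$ collapses, and $K_L\otimes M\simeq0$. Lemma \ref{lem:detect} gives $M\simeq0$. The argument for $D(\cA)$ is the same.
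\end{proof}

The next bound is not needed later, and it is not optimal for $k=\Q$.

\begin{prop}\label{prop:injdim}
If $k$ is countable and of finite weak global dimension $w$, then $\cA(G;k)$ has injective dimension at most $2r+w+2$.
\end{prop}

\begin{proof}
A comodule concentrated at $L$ is filtered by comodules $B_L\otimes_kN_0$, so it has flat dimension at most $r+w$ over $A$. Apply Lemma \ref{lem:detect} to the functors $\Tor^A_i(N',-)$, for $A$-modules $N'$, to see that every comodule $N$ has flat dimension at most $r+w$. Since $A$ is countable, $N$ has projective dimension at most $r+w+1$ over $A$ \cite{Simson}. By the previous proof, any comodule is a retract in $D(\cA)$ of a complex of extended comodules $\Gamma\otimes M$ in codegrees $0,\dots,r+1$. Finally $\Ext^*_{\cA}(N,\Gamma\otimes M)=\Ext^*_A(N,M)$.
\end{proof}

\section{From diagrams to comodules}\label{sec:stab}

\subsection{The underlying diagram of a comodule}
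The space $ET_L$ is the product of the spheres $S(\alpha_i^{\oplus\infty})$ over a basis of $L$. By Lemma \ref{lem:regular} and the Milnor sequence, $\pi^G_*F((ET_L)_+,\E^{\sm(n+1)}\sm S^V)$ is the $I_L$-adic completion of $(\Sigma^VA)^{(n)}$. Stabilization and the unit of $\E$ therefore give maps
$$u_V:\cO(V)(L)=\pi_*\Map_{\cP}((ET_L)_+,S^V)\lra\lim_j\,(\Sigma^VA)^{(n)}/I_L^j .$$
They are natural in $L$, compatible with the cosimplicial structure maps, and multiplicative in $V$. For $V=0$ they make each $A^{(n)}/I_L^j$ an $R(L)$-algebra.

If $\alpha\notin L$, then $u_\alpha$ takes the generator to $a_\alpha(1)$. If $\alpha\in L$, it takes the generator to a class $t_\alpha$ with $\alpha t_\alpha=a_\alpha(1)$. Modulo $I_L$, the class $t_\alpha$ is the generator given by the trivialization of $\alpha$ over $L^\perp$. Therefore:
\begin{equation}\label{eq:log}
\text{if $\alpha\in L$, then $t_\alpha$ is a generator and $\alpha$ is a unit multiple of $e_\alpha$ after completion at $I_L$.}
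\end{equation}

Define an exact functor $\Omega:D(d\cA)\to\Mod(R)$ by
$$(\Omega M)(L)=\Tot_n\holim_j\big(A^{(n)}/I_L^j\otimes^{\mathbf L}_{A^{(n)}}M^{(n)}\big).$$
Since $I_L$ is generated by a regular sequence, the homotopy limit is the derived completion of $M^{(n)}$. We have $(\Omega M)(0)=\Prim(M)$. Tensoring the maps $u_V$ with $M^{(n)}$ gives natural maps
$$\mu_V:\cO(V)\otimes\Omega M\lra\Omega\Sigma^VM,$$
with $\mu_{V\oplus W}\simeq\mu_V\circ\mu_W$.

The functor $k\otimes_{R(L)}(-)$ is given by a finite Koszul complex, so it commutes with the limits. By \eqref{eq:log} this is also the Koszul complex on generators of $I_L$, which is unchanged by completion. Thus there is a natural equivalence
\begin{equation}\label{eq:fibre}
k\otimes_{R(L)}(\Omega M)(L)\simeq\Prim(\Kos_L\otimes M).
\end{equation}
Up to a fixed shift, $k\otimes_{R(L)}N(L)$ is $\Map(\kappa_L,N)$.

\begin{lemma}\label{lem:omega}
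Let $N\in\cU$.
\begin{enumerate}[(i)]
\item The functor $M\mapsto\Map(N,\Omega M)$ preserves colimits.
\item The map $\Map(N,\Omega M)\to\Map(\cO(V)\otimes N,\Omega\Sigma^VM)$ induced by $\mu_V$ is an equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds for cells by \eqref{eq:fibre} and Proposition \ref{prop:gen}, and hence in general by Lemma \ref{lem:cells}.

For (ii), the fibre of the map is a colimit preserving functor of $M$. By Lemma \ref{lem:detect} and \eqref{eq:built}, we may assume that $M=\Kos_L\otimes M'[\cE_L^{-1}]$. The completion of $M^{(n)}$ at $I_{L'}$ is then $M^{(n)}$ itself if $L'\subseteq L$, and is zero otherwise. So $\Omega M$ is obtained from its value at $L$ by the right adjoint of evaluation at $L$, and
$$\Map(N,\Omega M)=\Map_{R(L)}(N(L),(\Omega M)(L)).$$
The same is true for $\Sigma^VM$. The map $\mu_\alpha$ is an equivalence at $L$: for $\alpha\in L$ by \eqref{eq:log}, and for $\alpha\notin L$ because $e_\alpha$ is inverted. Since $\cO(V)(L)$ is invertible, the result follows.
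\end{proof}

\subsection{Stabilization}
For a DG comodule $M$, put
$$\phi_LM=\Prim(\Kos_L\otimes M[\cE_L^{-1}]).$$
By Lemma \ref{lem:strata}, the homology of $\Kos_L\otimes M[\cE_L^{-1}]$ is $B_L\otimes_kH_*(\phi_LM)$.

\begin{thm}\label{thm:alg}
For any exhaustive sequence there is a $k$-linear equivalence $\Ind(\cU_\infty)\simeq D(d\cA)$ taking $(\cO(V),n)$ to $\Sigma^{V-V_n}A$. The functor $\Sigma^\infty:\Ind(\cU)\to D(d\cA)$ induced by $N\mapsto(N,0)$ satisfies
$$\Sigma^\infty\kappa_L\simeq A/I_L\qquad\text{and}\qquad\phi_L\Sigma^\infty N\simeq k\otimes_{R(L)}N(L),$$
naturally in $N$. The same statements hold for $D(\cA)$ and cochain complexes of graded $R$-modules, with $\cU$ closed under internal shifts.
\end{thm}

\begin{proof}
View $\Ind(\cU_\infty)$ as the category of exact functors on $\cU_\infty^{\mathrm{op}}$. By Lemma \ref{lem:omega}, the formula
$$(\Psi M)(N,n)=\Map(N,\Omega\Sigma^{V_n}M)$$
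defines a colimit preserving functor $\Psi:D(d\cA)\to\Ind(\cU_\infty)$. The map $u_V:\cO(V)\to\Omega\Sigma^VA$ gives a map
$$\eta:(\cO(V),n)\lra\Psi(\Sigma^{V-V_n}A).$$
Suppose that $\eta$ is an equivalence. Then, by Lemma \ref{lem:omega}(ii),
$$\Map(\Psi\Sigma^{V-V_n}A,\Psi M)\simeq\Map(\cO(V),\Omega\Sigma^{V_n}M)\simeq\Map(\Sigma^{V-V_n}A,M).$$
This equivalence is natural in $M$ and preserves identity maps, so it is inverse to the map induced by $\Psi$. Thus $\Psi$ is fully faithful on compact generators and takes them to compact generators. Hence it is an equivalence.

To study $\eta$ we use geometric fixed points. For fixed $L$, the maps $\cO(W_{l+1}^L)\to\cO(W_{l+1})$ make the objects $(\kappa_L\otimes\cO(V_l^L),l)$ into an inverse system. For $Z\in\Ind(\cU_\infty)$ put
$$\Phi^LZ=\colim_lZ(\kappa_L\otimes\cO(V_l^L),l).$$
These functors detect zero objects. Indeed, if $Z\ne0$, choose $L$ maximal such that $Z(\kappa_L,l)\neq0$ for some $l$. The module $\kappa_L\otimes\cO(V_l^L)$ is a shift of $\kappa_L$. By Lemma \ref{lem:cells} and maximality, all maps in the colimit are equivalences. So $\Phi^LZ\ne0$.

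We now calculate, omitting the fixed shift mentioned after \eqref{eq:fibre}. For a representable object, cofinality of the diagonal gives
$$\Phi^L(N,n)=\colim_l\Map\big(\kappa_L\otimes\cO(V_l^L),\cO(V_l/V_n)\otimes N\big)=\Sigma^{-2\dim V_n^L}k\otimes_{R(L)}N(L),$$
all the maps in the colimit being equivalences. For $\Psi M$ we use \eqref{eq:fibre}. The maps in the colimit are multiplication by the generators $t_\alpha$ for $\alpha\in L$ and by $a_\alpha$ for $\alpha\notin L$, so
$$\Phi^L\Psi M=\colim_l\Prim(\Kos_L\otimes\Sigma^{V_l/V_l^L}M)=\phi_LM.$$
The source of $\Phi^L\eta$ is therefore free of rank one over $k$. Its target is $\Ext^0(\Sigma^{V-V_n}B_L)$. The generator maps to a product of classes $t_\alpha^{\pm1}$ with $\alpha\in L$ and $a_\alpha^{\pm1}$ with $\alpha\notin L$. This is a primitive generator of the $B_L$-module $\Sigma^{V-V_n}B_L$, and so by Lemma \ref{lem:strata} it is a basis of the primitives. Hence $\eta$ is an equivalence.

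The two calculations also give the formula for $\phi_L\Sigma^\infty N$. Finally, let $L$ have rank $c$. Then $\Map_{R(L)}(k,-)=\Sigma^{2c}k[-c]\otimes_{R(L)}(-)$, so by \eqref{eq:fibre}
$$\Map(\Sigma^\infty\kappa_L,M)=\Map(\kappa_L,\Omega M)=\Map(\Sigma^{-2c}\Kos_L^\vee[c],M).$$
The classes $t_{\alpha_i}$ identify $\Sigma^{-2c}\Kos_L^\vee[c]$ with $A/I_L$. The proof for cochain complexes is the same, with the internal grading carried along.
\end{proof}

\section{The homology functor}\label{sec:homology}
Suppose that $r!$ is invertible in $k$. Proposition \ref{prop:top} and Theorems \ref{thm:formal} and \ref{thm:alg} give a $k$-linear equivalence $F:\Sp(G;k)\to D(d\cA)$ with $F(S^V)\simeq\Sigma^VA$ for all virtual representations $V$. We now adjust $F$ so that it takes $h_*$ to homology.

\subsection{Adapted homology theories}
Let $\pi:\cT\to\cB$ be a homology theory from an idempotent complete triangulated category to a graded abelian category with enough injectives. It is \emph{adapted} if for each injective $I$ there is an object $X_I$ with $\pi X_I\cong I$ such that $\pi:[Y,X_I]\to\Hom(\pi Y,I)$ is bijective for all $Y$.

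Homology $H_*:D(d\cA)\to\cA$ is adapted, with $X_I=I$. So is $h_*$. Indeed, $\Hom(h_*(-),I)$ is represented by an object $X_I$, and
$$h_*X_I=\colim_n[DY_n,X_I]_*=\colim_n\Ext^0(h_*Y_n\otimes I)=\Ext^0(\Gamma\otimes I)=I.$$

\begin{lemma}\label{lem:unique}
If adapted homology theories $\pi:\cT\to\cB$ and $\pi':\cT\to\cB'$ annihilate the same maps, there is an equivalence $\Theta:\cB\to\cB'$, commuting with the shift, such that $\Theta\pi\cong\pi'$.
\end{lemma}

\begin{proof}
Call a map null if $\pi$ annihilates it. Let $\cJ$ consist of the objects $X$ such that every null map into $X$ is zero. It contains the $X_I$. Any $X$ has a map to some $X_I$ whose fibre maps to $X$ by a null map, so each object of $\cJ$ is a retract of some $X_I$. Thus $\pi$ identifies $\cJ$ with the injectives of $\cB$, and $\pi'$ identifies it with the injectives of $\cB'$. The resulting equivalence of injectives extends to an equivalence $\Theta$.

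For any $X$, choose $X\to J^0$ with $J^0\in\cJ$ and null map from the fibre. Choose a map of the same kind from its cofibre to some $J^1\in\cJ$. Then $\pi X$ and $\pi'X$ are the kernels of the maps induced by $J^0\to J^1$. This gives the natural isomorphism.
\end{proof}

Define evenly built objects of $D(d\cA)$ using the $\Sigma^VA$ in place of the $S^V$. In either category, a \emph{cover} of an evenly built object $Q$ is a map $Q'\to Q$ with evenly built fibre.

\begin{lemma}\label{lem:null}
A map $f:X\to X'$ in $\Sp(G;k)$ is annihilated by $h_*$ if and only if the following holds: for every evenly built $Q$ and every map $Q\to X$, of any degree, there is a cover $Q'\to Q$ such that $Q'\to Q\to X\to X'$ is zero. The same criterion describes the maps of $D(d\cA)$ annihilated by $H_*$.
\end{lemma}

\begin{proof}
Suppose $h_*f=0$. Since $\E\sm Q$ is free, $[Q,\E\sm X']_*=\Hom_A(h_*Q,h_*X')$. So the composite $Q\to X'\to\E\sm X'$ is zero. By compactness $Q\to Y_n\sm X'$ is zero for some $n$, and $DY_n\sm Q\to Q$ is the required cover.

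Conversely, each element of $h_*X$ lies in the image of $h_*$ of a map $DY_n\to X$. Covers are surjective in $h_*$ by evenness, so the criterion implies $h_*f=0$.

In $D(d\cA)$ the same proof applies, with $\Gamma$ and $h_*Y_n$ in place of $\E$ and $Y_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, (i)$\Rightarrow$(ii)]
The equivalence $F$ matches the spheres, and so it matches evenly built objects and covers. By Lemma \ref{lem:null}, $h_*$ and $H_*F$ annihilate the same maps. Lemma \ref{lem:unique} gives a $k$-linear automorphism $\Theta$ of $\cA$, commuting with the shift, such that $\Theta h_*\cong H_*F$. It induces an automorphism of $D(d\cA)$, and $\Theta^{-1}F$ is the required equivalence.
\end{proof}

\subsection{The rational case}
Let $k=\Q$. Write $J=DE\cF_+$, where $\cF$ is the family of finite subgroups, and $\cO_{\cF}=\pi^G_*J$. We recall the following facts about the standard model.
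\begin{enumerate}[(R1)]
\item The theory $\pi^{\cA}_*$ is adapted. This is proved in \cite{tnq1} in the construction of the Adams spectral sequence.
\item A map is annihilated by $\pi^{\cA}_*$ if and only if it is annihilated by $\pi^G_*(J\sm-)$. Indeed, the latter is the value $M(1)$ of the object $M=\pi^{\cA}_*(-)$, and each $\phi^KM$ embeds naturally in a localization of $M(1)$ by \cite[Proposition 3.1]{tnq2}.
\item We have $\pi^H_*J=\prod_{F\subseteq H}H^*(B(H/F))$, where $F$ runs over finite subgroups. The $J$-module $J\sm S^V$ is a finite sum of even suspensions of summands of $J$. See \cite{tnq1} and \cite[Section 7]{GS}.
\end{enumerate}

\begin{prop}\label{prop:rational}
There is an equivalence $\cA(G;\Q)\simeq\cA(G)$ carrying $h_*$ to $\pi^{\cA}_*$.
\end{prop}

\begin{proof}
Put $A'=\pi^G_*(J\sm\E)$. We claim that $A'$ is faithfully flat over both $\cO_{\cF}$ and $A$. Granting this, comparison on spheres gives
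$$A'\otimes_{\cO_{\cF}}\pi^G_*(J\sm X)\cong\pi^G_*(J\sm\E\sm X)\cong A'\otimes_Ah_*X.$$
By (R2) the two theories then annihilate the same maps, and Lemma \ref{lem:unique} applies.

By (R3) and (B4), $J\sm\E$ is a colimit of retracts of finite sums of even suspensions of $J$, in each of which the unit splits off. So $A'$ is faithfully flat over $\cO_{\cF}$, and $\pi^H_*(J\sm\E)$ is even for all $H$. The proof of Lemma \ref{lem:regular} now applies to $J\sm\E$. With $H=L^\perp$ it gives
$$A'\otimes^{\mathbf L}_AB_L=\pi_*\Phi^H(J\sm\E)=B_L\otimes_\Q\pi_*\Phi^HJ,$$
with no higher Tor.

The ring $\pi_*\Phi^HJ$ is non-zero. Indeed, finitely many non-trivial characters of $H$ all remain non-trivial on some finite subgroup $F$, and their Euler classes are units in the factor of $\pi_*^HJ$ indexed by $F$. So on $A$-modules concentrated at $L$, the functor $A'\otimes_A(-)$ has no higher Tor and kills no non-zero module. For any $A$-module $N$, the complex $K_L\otimes N$ lies in codegrees $\geq0$. Lemma \ref{lem:detect}, applied to $\Tor_i^A(A',-)$ for $i>0$, shows that $A'$ is flat. If $A'\otimes_AN=0$, then every $K_L\otimes N$ is acyclic, and $N=0$ by the same lemma.
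\end{proof}

\part{Small primes}
For the rest of the paper, $p\leq r$ is a prime and $P=(p\Lambda)^\perp$ is the subgroup of elements of $G$ of order dividing $p$. For $K\subseteq P$, the notation $\dim K$ means dimension over $\Fp$. We write $\pi^1_*$ for non-equivariant homotopy groups.

\section{Divisibility of the fundamental class}\label{sec:div}

\begin{prop}\label{prop:div}
Suppose that $Y\in\Sp(G;k)$ satisfies $\pi_n^KY=0$ whenever $K\subseteq P$ and $n<-\dim K$. Then, for any map $y:\Sigma^{-r}G/P_+\to Y$, the image of $y_*:H_r(G/P;k)\to\pi^1_0Y$ lies in $p\cdot\pi^1_0Y$.
\end{prop}

\begin{proof}
Write $G=G'\times G''$ with $G'$ of rank $p$, and $P=P'\times P''$ accordingly. The fundamental class of $G''/P''$ gives a $G'$-map $\Sigma^{r-p}G'/P'_+\to G/P_+$ preserving fundamental classes. So we may assume that $r=p$ and $G=\mathbb R^p/\Z^p$.

Let $t_1,\dots,t_p$ be the coordinates, and put $t_0=0$. Let $\Pi$ be the poset of proper subtori obtained by equating some of $t_0,\dots,t_p$. It is closed under intersection, and its least element is the trivial subgroup. Let $C\subset G$ be the union of these subtori, so that $C\simeq\hocolim_{S\in\Pi}S$. Consider the $G$-space
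$$W=\hocolim_{S\in\Pi}G/(S\cap P)\lra G/P.$$
It has a cell $G/(S_0\cap P)\times\Delta^n$ for each chain $S_0\subsetneq\dots\subsetneq S_n$ in $\Pi$. Here $n\leq p-1-\dim(S_0\cap P)$, so $\pi_{n-p}^{S_0\cap P}Y=0$. Therefore $y$ is null on $\Sigma^{-p}W_+$, and factors through the mapping cone. It suffices to prove that the image of the fundamental class of $G/P$ in $H_p(G/P,W;\Z)$ is divisible by $p$.

Let $\mu$ be multiplication by $p$. It identifies $G/P$ with $G$, and $S/(S\cap P)$ with $S$. The resulting inclusions $S\to G/(S\cap P)$ give a map of pairs
$$f:(G,C)\lra(G/P,W)$$
which preserves the fundamental class. The composite $S\xrightarrow{\mu}S\to G/(S\cap P)$ is the inclusion $S\subset G$ followed by the projection. So $f\mu$ factors through the pair $(G,\hocolim_\Pi G)$. This pair has no homology, because $\Pi$ has a least element. Thus $f_*\mu_*=0$.

The complement of $C$ consists of $p!$ open simplices $\Delta_\sigma$, one for each ordering $\sigma$ of $t_1,\dots,t_p$ in $(0,1)$. They form a basis of $H_p(G,C)$, and $[G]=\sum_\sigma[\Delta_\sigma]$. Let $\Delta$ be the simplex $0<t_1<\dots<t_p<1$, and let $t\in\Delta_\sigma$. The preimages of $t$ under $\mu$ lying in $\Delta$ are the points $(t+m)/p$, where
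$$0\leq m_1\leq\dots\leq m_p\leq p-1$$
are integers with $m_i<m_{i+1}$ whenever $t_i>t_{i+1}$. If there are $d$ such descents, the number of preimages is $\binom{2p-1-d}{p}$. Since $0\leq d\leq p-1$, this number is $1$ modulo $p$. The map $\mu$ preserves orientation, so $\mu_*[\Delta]\equiv[G]$ modulo $p$. Applying $f_*$ shows that $f_*[G]$ is divisible by $p$.
\end{proof}

For example, when $p=2$ the square is cut into two triangles $\Delta$ and $\Delta'$, and $\mu_*[\Delta]=3[\Delta]+[\Delta']=[G]+2[\Delta]$.

\section{A comodule that cannot be realized}\label{sec:unreal}

\subsection{A calculation on the poset of subspaces}
Let $U$ be a finite dimensional vector space over $\Fp$, and let $\Theta$ be a functor from the poset of its subspaces to complexes. Write $\tau_U\Theta$ for the cofibre of $\hocolim_{U'\subsetneq U}\Theta(U')\to\Theta(U)$.

\begin{lemma}\label{lem:building}
If $\Theta(U')=\ext^i(U/U')$, the homology of $\tau_U\Theta$ is concentrated in degree $\dim U$.
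\end{lemma}

\begin{proof}
We use induction on $u=\dim U$, the case $u=0$ being clear. Choose a line $\ell$. Remove from the poset of proper subspaces the hyperplanes $H$ complementary to $\ell$. In what remains, the subspaces containing $\ell$ are cofinal, since their inclusion has the left adjoint $U'\mapsto U'+\ell$. Putting back the maximal elements $H$ gives a cofibre sequence
$$\bigoplus_H\tau_H\Theta\lra\tau_{U/\ell}\Theta\lra\tau_U\Theta.$$
For $U'\subseteq H$ we have $\Theta(U')=\ext^i(H/U')\oplus\ext^{i-1}(H/U')$. So by induction the first two terms have homology only in degree $u-1$. Each map $\tau_H\Theta\to\tau_{U/\ell}\Theta$ is induced by projection onto the first summand, and so it is split surjective. The result follows.
\end{proof}

\subsection{Construction of the comodule}
In this subsection $k=\Fp$, and we work with cochain complexes of graded objects. For $p\Lambda\subseteq L\subseteq\Lambda$ put $d(L)=\dim(\Lambda/L)=\dim L^\perp$.

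\begin{prop}\label{prop:comodule}
There is a comodule $M$ in $\cA(G;\Fp)$, and a map $m:A/I_{p\Lambda}\to M$, with the following properties.
\begin{enumerate}[(i)]
\item For $L\supseteq p\Lambda$, the cohomology of $\phi_LM$ is an exterior algebra on $d(L)$ generators, additively, with $\ext^i$ in codegree $-i$ and internal degree $-2i$.
\item If $\alpha\notin p\Lambda$, then $e_\alpha$ is not a zero divisor on $M$.
\item The element $m(1)$ is non-zero in $M/I_\Lambda M$.
\end{enumerate}
\end{prop}

\begin{proof}
Define an $R$-module $N$ by $N(L)=\Sym(L/p\Lambda)$ if $L\supseteq p\Lambda$, and $N(L)=0$ otherwise. The cells are compact, so $\Ind(\cU)$ is the localizing subcategory of $R$-modules that they generate. Let $N^c\to N$ be the cellular approximation. It is an equivalence after applying any functor $k\otimes_{R(L)}(-)(L)$. Put $M=\Sigma^\infty N^c$, which for the moment is an object of $D(\cA)$.

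For $L\supseteq p\Lambda$, the module $N(L)$ is the quotient of $R(L)=\Sym(L/pL)$ by the subspace $p\Lambda/pL$, of dimension $d(L)$. So Theorem \ref{thm:alg} gives (i), and shows that $\phi_LM\simeq0$ for the other subgroups $L$. By \eqref{eq:built}, the complex $K_L\otimes M$ has cohomology in codegrees $\geq r-d(L)$ if $L\supseteq p\Lambda$, and is acyclic otherwise. By Lemma \ref{lem:detect}, $M$ has no cohomology in negative codegrees.

Next we show that $M$ has no cohomology in positive codegrees. Filter $N$ by its restrictions to an increasing sequence of downward closed sets in the finite poset of subgroups containing $p\Lambda$, extended by the left adjoint of restriction. The subquotients are the modules $\iota_LQ_L$, where
$$Q_L=\mathrm{cofibre}\Big(\hocolim_{p\Lambda\subseteq L'\subsetneq L}R(L)\otimes^{\mathbf L}_{R(L')}N(L')\lra N(L)\Big).$$
Put $U=L/p\Lambda$ and $u=\dim U$. The derived tensor product is the Koszul complex of the linear map $p\Lambda/pL'\to L/pL$. This map has kernel $pL/pL'\cong L/L'$ and cokernel $U$. So, naturally in $L'$,
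$$\Tor_i^{R(L')}(R(L),N(L'))\cong\Sym(U)\otimes\ext^i(L/L').$$
By Lemma \ref{lem:building} and the spectral sequence of the homotopy colimit, $Q_L$ has cohomology only in codegrees $\leq-u$. Its cohomology modules are supported on a linear subspace of dimension $u$. Hence the local cohomology complex $Q_L^{\mathrm{tors}}$ of $Q_L$, at the augmentation ideal of $R(L)$, has cohomology only in codegrees $\leq0$. It is therefore obtained from internal shifts of $k$ by colimits and extensions.

The cellular approximation of $\iota_LQ_L$ is $\iota_LQ_L^{\mathrm{tors}}$, since this is cellular and $k\otimes_{R(L)}Q_L^{\mathrm{tors}}\simeq k\otimes_{R(L)}Q_L$. Thus $M$ is obtained by colimits and extensions from internal shifts of the comodules $\Sigma^\infty\kappa_L=A/I_L$. It follows that $M$ has no cohomology in positive codegrees, and so $M$ is a comodule.

For (ii), the complex $K_L\otimes K(\alpha)\otimes M$ is equivalent to $K_L\otimes M$ if $\alpha\in L$, and is acyclic otherwise. In the first case $L\neq p\Lambda$, so it has no cohomology in codegree $0$. By Lemma \ref{lem:detect}, $H^0(K(\alpha)\otimes M)=0$.

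Finally, $N(p\Lambda)=k$ gives a map $\kappa_{p\Lambda}\to N^c$, and we let $m$ be its image under $\Sigma^\infty$. The map $\phi_\Lambda m$ is $k\otimes^{\mathbf L}_{R(p\Lambda)}k\to k$, which is an isomorphism in codegree $0$. This gives (iii).
\end{proof}

\subsection{Proof of the converse}

\begin{proof}[Proof of Theorem \ref{thm:main}, (iii)$\Rightarrow$(i)]
Suppose that $r!$ is not invertible in $k$, and choose a prime $p\leq r$ with $k/p\neq0$. The comodule $M_k=M\otimes_{\Fp}k/p$ is an object of $\cA(G;k)$. Suppose that $h_*Y\cong M_k$.

Let $K=L^\perp\subseteq P$. By \eqref{eq:orbit}, $D(G/K_+)$ is the smash product of the cofibres of the maps $S^{-\alpha_i}\to S^0$. This gives a finite spectral sequence of comodules with $E^1=\Kos_L\otimes M_k$, converging to $\pi_*^K(\E\sm Y)$. After inverting $\cE_L$, it converges to $B_L\otimes_k\pi_*\Phi^KY$. From $E^2$ onwards its terms are then concentrated at $L$, so taking primitives is exact by Lemma \ref{lem:strata}. By Proposition \ref{prop:comodule}(i) we obtain a spectral sequence
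$$E^2_i=k/p\otimes\ext^i(\Fp^{\dim K})\Longrightarrow\pi_*\Phi^KY,$$
with $E^2_i$ in total degree $-i$. We draw three conclusions.
\begin{enumerate}[(a)]
\item We have $\pi_n\Phi^KY=0$ for $n<-\dim K$.
\item For $K=1$ we have $\pi_0^1Y\cong k/p$ and $\pi^1_*(\E\sm Y)=M_k/I_\Lambda M_k$.
\item For $K=P$, the edge map identifies $\pi_{-r}\Phi^PY$ with $E^2_r=\Hom_{\cA}(A/I_{p\Lambda},M_k[\cE_{p\Lambda}^{-1}])$.
\end{enumerate}

By isotropy separation, $Y^K$ has a finite filtration with subquotients $(\Phi^JY)_{hK/J}$ for $J\subseteq K$. So (a) shows that $Y$ satisfies the hypothesis of Proposition \ref{prop:div}, and that $\pi^P_{-r}Y\to\pi_{-r}\Phi^PY$ is surjective. The Wirthm\"uller isomorphism gives $\Sigma^{-r}G/P_+\simeq D(G/P_+)$. By (c), there is therefore a map
$$y:\Sigma^{-r}G/P_+\simeq D(G/P_+)\lra Y$$
such that $h_*y:A/I_{p\Lambda}\to M_k$ agrees with $m$ after inverting $\cE_{p\Lambda}$. By Proposition \ref{prop:comodule}(ii), $h_*y=m$.

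Let $z\in\pi_0^1Y$ be the class underlying the composite $S^0\to D(G/P_+)\to Y$. Its Hurewicz image in $\pi^1_*(\E\sm Y)=M_k/I_\Lambda M_k$ is the class of $m(1)$, which is non-zero by Proposition \ref{prop:comodule}(iii). On the other hand, $z$ lies in the image of $y_*$. By Proposition \ref{prop:div} it lies in $p\cdot\pi_0^1Y$, which is zero by (b). This contradiction shows that $M_k$ is not realizable.
\end{proof}

Together with Section \ref{sec:homology}, this completes the proof of Theorem \ref{thm:main}.

\end{document}
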